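\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\arsinh}{arsinh}

\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\vp{\varphi}
\def\one{\mathbf{1}}
\def\step#1{\smallskip\noindent{\em Step #1.\,}}

\title[The capacity of Schr\"odinger spectra]
{A sharp lower bound on the capacity of Schr\"odinger spectra in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

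\begin{abstract}
The spectrum of a Schr\"odinger operator $-\Delta+V$ on $\R^N$ with a bounded potential can have Hausdorff dimension zero. Damanik and Fillman asked whether its size can nevertheless be bounded from below. In dimension $1$, an answer in terms of potential theory is due to Eichinger and Luki\'c. In higher dimension, to our knowledge, it was not known whether the spectrum can have zero capacity, nor, for $N\geq4$, whether it can be countable.

We answer the question in every dimension. We prove an explicit, asymptotically sharp lower bound on the logarithmic capacity of the essential spectrum. It follows from an optimal estimate on the Martin function of this set, which also controls the sum of the squared sizes of the gaps. We then show that the essential spectrum of any complete noncompact manifold with Ricci curvature bounded from below has positive capacity, and that the same is true of the limit spectrum of closed manifolds with a common Ricci lower bound and diverging diameter.
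\end{abstract}

\maketitle

\section{Introduction}

In \cite[Question 6]{DF}, Damanik and Fillman raised the following problem: if $V$ is a bounded real function on $\R^N$, is there some sense in which the essential spectrum $S$ of the operator
\begin{equation}\label{H}
H=-\Delta+V(x)
\end{equation}
cannot be too small?

When $V$ is constant, $S$ is a half-line. In general, perturbation theory shows that $S$ meets every closed interval of length $\sup V-\inf V$ contained in $[\inf V,+\infty)$. This does not prevent $S$ from being an arithmetic progression, which is what happens for the Laplacian with a constant magnetic field in the plane.

For the usual notions of size the answer is negative. Moser \cite{Moser81} found almost periodic potentials on the line for which $S$ is nowhere dense. Damanik, Fillman and Luki\'c \cite{DFL} obtained spectra of Hausdorff dimension zero for $N=1$, and Damanik, Fillman and Gorodetski \cite{DFG} did so for every $N$.

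A finer notion is the logarithmic capacity, denoted by $\capa$. Sets of zero capacity are called {\em polar}. Countable sets are polar, and polar sets have Hausdorff dimension zero. On the lattice $\Z^N$, a classical argument shows that the spectrum has capacity at least~$1$ (see \cite{Simon} for Jacobi matrices). Indeed, a monic polynomial of degree $n$ in the operator has a matrix entry of modulus $1$, between two sites at distance $n$ on an axis, so it cannot be less than $1$ in modulus on the whole spectrum. This argument is not available for \eqref{H}.

On the line, Johnson and Moser \cite{JM} proved that $S$ is not polar if $V$ is almost periodic. Eichinger and Luki\'c \cite{EL} treated all uniformly locally integrable potentials, settling some conjectures of Simon \cite{Simon}. They showed that $S$ is not polar, and that its Martin function has an expansion at $-\infty$ whose second coefficient is at most the mean of $V$. Both works rest on the growth of the solutions of the ordinary differential equation.

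Much less is known for $N\geq2$. Bourgain and Klein \cite{BK} proved that the density of states is log-H\"older continuous, with exponent $1/4$ if $N=2$ and $1/8$ if $N=3$. It follows that $S$ is uncountable in these dimensions, but the exponents are too small to give positive capacity. Their proof uses quantitative unique continuation and does not extend to $N\geq4$. There, we know of no result excluding that $S$ is countable.

Our approach requires neither unique continuation nor any information on the solutions at energies in the spectrum. We consider the exponential rate of decay of the resolvent $(H-z)^{-1}$ between two distant regions. This rate is superharmonic in $z$ outside the spectrum, and so a small spectrum forces a fast decay for {\em all} $z$. But if $z$ lies below the spectrum, the resolvent produces positive supersolutions, and these cannot decay too fast. The use of subharmonicity in the energy is familiar from the theory of Lyapunov exponents \cite{CrS,EL}, and the link between the shape of the spectrum and the decay of the resolvent is classical for band matrices \cite{DMS}.

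\subsection{Statement of the main results}
We do not need $V$ to be bounded. We assume that $V\in L^1_{loc}(\R^N)$ is real and that its negative part satisfies
\begin{equation}\label{V-}
\int V^-|u|^2\leq\vartheta\int|\nabla u|^2+C\int|u|^2\quad\text{for all }u\in H^1(\R^N),
\end{equation}
with some $\vartheta<1$ and $C>0$. Then $H$ is the self-adjoint operator associated with the closed, semibounded form
$$Q(u):=\int|\nabla u|^2+V|u|^2,\qquad u\in H^1(\R^N),\quad V^+|u|^2\in L^1(\R^N).$$
Its spectrum is $\sigma(H)$, its essential spectrum is $S$, and $\lambda_0:=\inf S$.

The potential enters our estimates through the least mean energy of a bump sliding along a long segment:
\begin{equation}\label{m}
m:=\inf_{\vp}\ \varliminf_{L\to+\infty}\ \inf_{x\in\R^N,\ |e|=1}\ \frac1L\int_0^LQ\big(\vp(\cdot-x-se)\big)\,ds,
\end{equation}
where $\vp$ ranges over the real functions in $C_c^\infty(\R^N)$ with $\|\vp\|_2=1$. We check in Lemma \ref{lem:mean} that
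\begin{equation}\label{mean}
m\leq\varliminf_{R\to+\infty}\ \inf_{y\in\R^N}\ \frac1{|B_R|}\int_{B_R(y)}V.
\end{equation}
In particular, $m\leq\sup V$. The following result answers the question of \cite{DF}.

\begin{theorem}\label{thm:cap}
Let $N\geq1$ and assume that $m<+\infty$. Then $\lambda_0\leq m$ and, for every $\Lambda>m$,
\begin{equation}\label{cap}
\capa\big(S\cap[\lambda_0,\Lambda]\big)\geq4(\Lambda-\lambda_0)\exp\left(-4\,\frac{\Lambda-\lambda_0}{\Lambda-m}\right).
\end{equation}
In particular, the essential spectrum associated with a bounded potential is never polar, and never countable.
\end{theorem}

The estimate does not depend on the dimension. Constant potentials show that the range $\Lambda>m$ cannot be enlarged, and the harmonic oscillator shows that the assumption $m<+\infty$ cannot be dropped.

We derive Theorem \ref{thm:cap} from a statement about the whole set $S$. We recall the relevant notions from \cite[Sections 1 and 2]{EL}, see also \cite{Ancona,Ben}. A property holds {\em quasi-everywhere} (q.e.) if it holds outside a polar set. Let $E\subset\R$ be closed, non-polar, bounded from below and unbounded from above. Up to a constant factor, there is exactly one positive harmonic function in $\CC\setminus E$ which is bounded on bounded sets and tends to $0$ at q.e.\ point of $E$. This is the {\em Martin function} $M_E$. The ratio $M_E(z)/\sqrt{-z}$ has a finite limit as $z\to-\infty$. If the limit is positive, $E$ is called an {\em Akhiezer--Levin set}, and $M_E$ is normalised so that the limit is $1$. We then set
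$$a_E:=\lim_{z\to-\infty}2\sqrt{-z}\,\big(M_E(z)-\sqrt{-z}\big)\in(-\infty,+\infty].$$
The limit exists by \eqref{Herglotz} below. For a half-line, $a_{[b,+\infty)}=b$.

\begin{theorem}\label{thm:Martin}
Let $N\geq1$ and assume that $m<+\infty$. Then $S$ is an Akhiezer--Levin set and
$$M_S(z)\leq\sqrt{m-z}\quad\text{for all }z<\inf\sigma(H).$$
In particular, $a_S\leq m$.
\end{theorem}

For $N=1$, the Akhiezer--Levin property and the bound on $a_S$ by the mean of $V$ correspond to \cite[Theorems 1.1 and 1.2]{EL}, which are stated on the half-line.

By a {\em generalised gap} of a closed set $E$ we mean a bounded open interval whose intersection with $E$ is polar.

\begin{corollary}\label{cor:gaps}
Assume that $m<+\infty$.
\begin{enumerate}
\item[(i)] Any family of disjoint generalised gaps $(\alpha_j,\beta_j)\subset(\lambda_0,+\infty)$ of $S$ satisfies
\begin{equation}\label{gaps}
\sum_j\Big(\sqrt{\beta_j-\lambda_0}-\sqrt{\alpha_j-\lambda_0}\Big)^2\leq2(m-\lambda_0).
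\end{equation}
\item[(ii)] Either $S$ contains $[m,+\infty)$, or $S\cap(-\infty,m)$ is not polar.
\end{enumerate}
\end{corollary}

Estimates of the type \eqref{gaps} are classical for periodic potentials on the line \cite{MO,KK}.

These results are sharp in every dimension. In Proposition \ref{pro:sharp} we exhibit bounded potentials on $\R^N$ with a spectral gap and with $a_S=m$, for which the ratio of the two sides of \eqref{cap}, or of \eqref{gaps}, is arbitrarily close to $1$. For $N\geq2$, we do not claim that the constants remain optimal if $m$ is replaced by the volume average in~\eqref{mean}.

Next, we consider the Laplacian on a complete noncompact manifold. The essential spectrum can be empty if the curvature tends to $-\infty$ \cite{DL}. If instead
\begin{equation}\label{Ric}
\Ric\geq-(N-1)\kappa^2,\qquad\kappa\geq0,
\end{equation}
Donnelly \cite{Don} showed that it meets $[0,h^2/4]$, where $h:=(N-1)\kappa$. It equals $[0,+\infty)$ if $\kappa=0$, by a theorem of Wang \cite{Wang}, but it can have many gaps if $\kappa>0$, see Lott \cite{Lott} and Schoen and Tran \cite{ST}. We also treat sequences of closed manifolds. The {\em limit spectrum} of a sequence of operators $H_j$ is the closed set
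$$\Big\{\lambda\in\R\ :\ \varliminf_{j\to\infty}\dist\big(\lambda,\sigma(H_j)\big)=0\Big\}.$$

\begin{theorem}\label{thm:Ric}
Consider connected, complete Riemannian manifolds of dimension $N\geq2$ satisfying \eqref{Ric}. Let $E$ be either the essential spectrum of $-\Delta$ on a noncompact one, or the limit spectrum of $-\Delta$ on a sequence of closed ones whose diameters tend to $+\infty$. Then $E$ is an Akhiezer--Levin set and
\begin{equation}\label{MRic}
M_E(z)\leq\frac h2+\sqrt{\frac{h^2}4-z}\quad\text{for all }z<0.
\end{equation}
For every $\Lambda>h^2$, the capacity of $E\cap[0,\Lambda]$ is at least a positive constant depending only on $\Lambda$ and $h$. Moreover, for every $\Lambda>0$, any family of disjoint generalised gaps $(\alpha_j,\beta_j)\subset(0,\Lambda)$ of $E$ satisfies
\begin{equation}\label{gapsRic}
\sum_j\big(\sqrt{\beta_j}-\sqrt{\alpha_j}\big)^2\leq8h\sqrt\Lambda.
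\end{equation}
\end{theorem}

No assumption is made on the volume or on the injectivity radius. For $\kappa=0$, inequality \eqref{gapsRic} gives back Wang's theorem. The second case implies, for instance, that a closed set containing the spectra of closed hyperbolic surfaces of arbitrarily large genus has positive capacity in $[0,\Lambda]$ for all $\Lambda>1$. This is a counterpart of the capacity bound of Koll\'ar and Sarnak \cite{KS} for sets containing the spectra of infinitely many cubic graphs. We do not know whether the threshold $h^2$ is optimal. The hyperbolic space shows that it cannot be lowered below $h^2/4$.

Table \ref{tab} collects the bounds.

\begin{table}[ht]\small
\caption{{\em Thickness of the spectral set $E$}}\label{tab}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{l|l|l}
\hline
Setting & Bound on $M_E(z)$ & $E\cap(-\infty,\Lambda]$ is non-polar for\\
\hline
$-\Delta+V$ on $\R^N$ & $\sqrt{m-z}$ & $\Lambda>m$\\
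$-\Delta$ under \eqref{Ric} & $h/2+\sqrt{h^2/4-z}$ & $\Lambda>h^2$\\
\hline
\end{tabular}
\end{table}

\section{The Martin function}\label{sec:Martin}

We use the following facts, for which we refer to \cite[Chapters 3 and 4]{Ran}. Relatively closed polar sets are removable for locally bounded harmonic functions and for nonnegative superharmonic functions. In a plane domain with non-polar boundary, the Dirichlet problem with bounded, q.e.\ continuous data has a unique bounded solution attaining the data q.e. In such a domain the {\em extended maximum principle} holds: a subharmonic function which is bounded from above, and has nonpositive upper limit at q.e.\ boundary point, is nonpositive. No condition is needed at $\infty$.

For $b\in\R$ we set
$$p_b(z):=\re\sqrt{b-z}\geq0.$$
This function is subharmonic and uniformly $\frac12$-H\"older continuous in $\CC$. It vanishes on $[b,+\infty)$ and is harmonic elsewhere. In particular, $p_b-p_{b'}$ is bounded for all $b,b'$.

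Let $E\subset[b,+\infty)$ be an Akhiezer--Levin set. The function $\zeta\mapsto M_E(b+\zeta^2)$ is positive and harmonic in the upper half-plane, where $p_b(b+\zeta^2)=\im\zeta$. The Herglotz representation and the normalisation of $M_E$ give
\begin{equation}\label{Herglotz}
M_E(b+\zeta^2)=\im\zeta+\frac1\pi\int_\R\frac{\im\zeta}{|\zeta-t|^2}\,d\nu(t),\qquad\im\zeta>0,
\end{equation}
for some nonnegative measure $\nu$. Hence $M_E\geq p_b$. Taking $\zeta=ik$ and letting $k\to+\infty$, we find by monotone convergence that $a_E=b+\frac2\pi\nu(\R)\geq b$.

The main result of this section says that the Martin function is a lower bound for the rate of decay of the resolvent. Here each $H_j$ is either an operator of the form \eqref{H}, or $-\Delta$ on a complete manifold.

\begin{proposition}\label{pro:rate}
Assume that $H_j\geq b$ for all $j$, and let $E$ be the limit spectrum. Let $f_j,g_j$ be functions of unit $L^2$ norm whose supports are at distance $L_j\to+\infty$. Assume that there is a function $\gamma:(-\infty,b)\to\R$ such that
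\begin{equation}\label{lower}
\varliminf_{j\to\infty}\frac1{L_j}\log\big|\langle(H_j-z)^{-1}f_j,g_j\rangle\big|\geq-\gamma(z)\quad\text{for all }z<b.
\end{equation}
Then $E$ is an Akhiezer--Levin set and $M_E\leq\gamma$ in $(-\infty,b)$.
\end{proposition}

It relies on the next criterion, which is proved right afterwards.

\begin{lemma}\label{lem:major}
Let $E\subset[b,+\infty)$ be closed. Assume that there is a superharmonic function $w\not\equiv+\infty$ in $\CC\setminus E$ with $w\geq p_b$. Then $E$ is an Akhiezer--Levin set and $M_E\leq w$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:rate}]
Set $\Omega:=\CC\setminus E$, which is connected, and
$$G_j(z):=\langle(H_j-z)^{-1}f_j,g_j\rangle,\qquad v_j:=L_j^{-1}\log|G_j|.$$

\step{1} {\em An upper bound for $\re z<b$.}

This is the standard estimate of \cite{CT,Agmon}. Take $0<a<\sqrt{b-\re z}$ and set
$$u:=(H_j-z)^{-1}f_j,\qquad\theta:=a\min\{\dist(\cdot,\supp f_j),L_j\}.$$
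Since $\theta$ is bounded and Lipschitz-continuous, $e^\theta u$ and $e^{2\theta}u$ belong to the domain of the form $Q_j$ of $H_j$. We test the equation for $u$ against $e^{2\theta}u$ and take the real part. As $\theta=0$ on $\supp f_j$, we get
$$Q_j(e^\theta u)-\int\big(|\nabla\theta|^2+\re z\big)|e^\theta u|^2=\re\langle f_j,e^\theta u\rangle.$$
Thus $\|e^\theta u\|_2\leq(b-\re z-a^2)^{-1}$. Because $\theta=aL_j$ on $\supp g_j$, it follows that $|G_j(z)|\leq e^{-aL_j}(b-\re z-a^2)^{-1}$. Therefore
\begin{equation}\label{upper}
\varlimsup_{j\to\infty}v_j(z)\leq-\sqrt{b-\re z}\quad\text{if }\re z<b.
\end{equation}

\step{2} {\em Passage to the limit.}

Let $U$ be a connected open set containing $b-1$, with compact closure in $\Omega$. By the definition of $E$, there is $\delta>0$ such that $\dist(U,\sigma(H_j))\geq\delta$ for large $j$. For such $j$, the function $v_j$ is subharmonic in $U$ and $v_j\leq L_j^{-1}\log(1/\delta)$. By \eqref{lower}, $v_j(b-1)$ stays bounded from below as $j\to\infty$.

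We apply the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor} on an exhaustion of $\Omega$ by such sets $U$. It provides a subsequence which converges in $L^1_{loc}(\Omega)$ to a subharmonic function $v\not\equiv-\infty$, and along which $\varlimsup v_j\leq v$ everywhere, with equality a.e. We deduce from \eqref{lower} that
\begin{equation}\label{vgamma}
v\geq-\gamma\quad\text{in }(-\infty,b).
\end{equation}
We also deduce that $v\leq0$ a.e.\ in $\Omega$ and, by \eqref{upper}, that $v(z)\leq-\sqrt{b-\re z}$ for a.e.\ $z$ with $\re z<b$. By the sub-mean value property, these two inequalities hold everywhere in the respective sets.

\step{3} {\em Conclusion.}

The function $p_b+v$ is subharmonic in the upper and lower half-planes, where it is at most $|b-z|^{1/2}$. Its upper limit at any real point $x$ is nonpositive. For $x<b$, this follows from the upper semicontinuity of $v$ and from $v(x)\leq-p_b(x)$. For $x\geq b$, it follows from $v\leq0$ and $p_b(x)=0$. The Phragm\'en--Lindel\"of principle in a half-plane then gives $p_b+v\leq0$ outside the real axis, and the same inequality holds on $\Omega\cap\R$ by Step 2. We conclude by applying Lemma \ref{lem:major} with $w=-v$ and using \eqref{vgamma}.
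\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:major}]
If $E$ were polar, $w$ would extend to a nonnegative superharmonic function in $\CC$. It would then be constant, contradicting $w\geq p_b$. If $E$ were bounded, the mean of $w$ on $\{|z|=r\}$ would be a concave function of $\log r$ for large $r$, whereas the mean of $p_b$ grows like $\sqrt r$. Hence $E$ is non-polar and unbounded.

Set $\Omega:=\CC\setminus E$ and, for $T>b$,
$$E_T:=E\cup[T,+\infty),\qquad\Omega_T:=\CC\setminus E_T.$$
Let $M_T$ be the difference between $p_T$ and the bounded solution of the Dirichlet problem in $\Omega_T$ with data $p_T|_{E_T}$. Then $M_T$ is harmonic in $\Omega_T$ and tends to $0$ q.e.\ on $E_T$. Moreover $M_T(\bar z)=M_T(z)$, and $M_T-p_b$ is bounded. The extended maximum principle, applied successively to $p_b-M_T$, to $M_T-w$ and to $M_T-M_{T'}$, yields
$$p_b\leq M_T\leq M_{T'}\leq w\quad\text{in }\Omega_T,\ \text{ for }T<T'.$$
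By Harnack's theorem, $M_T$ increases to a harmonic function $M$ in $\Omega$ as $T\to+\infty$, and $p_b\leq M\leq w$.

We claim that $M$ is bounded on bounded sets. For $\tau>0$, the function
$$z\mapsto M_T(z)-M_T(\bar z+2i\tau)$$
is bounded and harmonic in $\Omega_T\cap\{\im z<\tau\}$. It vanishes on $\{\im z=\tau\}$ and has a nonpositive limit q.e.\ on $E_T$, so it is nonpositive. Since $\tau$ is arbitrary, $M_T(x+iy)$ is nondecreasing in $|y|$. The same is then true of $M$. The claim follows, because $M$ is continuous on every horizontal line other than $\R$.

Now let $D$ be an open disc centred at $b$, and let $C$ be the supremum of $M$ on $\overline D\cap\Omega$. Let $\chi$ solve the Dirichlet problem in $D\cap\Omega$ with data $0$ on $E\cap D$ and $1$ on $\partial D$. For large $T$, the extended maximum principle gives $M_T\leq C\chi$ in $D\cap\Omega$. Hence $M\leq C\chi$, and $M$ tends to $0$ q.e.\ on $E\cap D$.

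Thus $M$ is a Martin function of $E$. As $M\geq p_b$, the limit $c$ of $M(z)/\sqrt{-z}$ at $-\infty$ is at least $1$. Therefore $E$ is an Akhiezer--Levin set and $M_E=M/c\leq w$.
\end{proof}

The lemma also shows that polar parts can be discarded. Suppose that $E$ is an Akhiezer--Levin set, that $E'\subset E$ is closed and that $E\setminus E'$ is polar. Then $M_E$ extends harmonically to $\CC\setminus E'$. By Lemma \ref{lem:major} and the uniqueness of the Martin function,
\begin{equation}\label{polar}
E'\text{ is an Akhiezer--Levin set and }M_{E'}=M_E.
\end{equation}
This applies to the spectrum and the essential spectrum of an operator, which differ by a countable set.

The next two lemmas convert an upper bound on $M_E$ into information on the size of $E$.

\begin{lemma}\label{lem:cap}
Let $E\subset[b,+\infty)$ be an Akhiezer--Levin set and let $\Lambda>b$. Set
$$\ell:=\Lambda-b,\qquad K:=E\cap[b,\Lambda],\qquad c:=\frac{\ell}{\log(4\ell/\capa K)},$$
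with $c:=0$ if $K$ is polar. Then
\begin{equation}\label{Mcap}
M_E(z)\geq\sqrt{\Lambda-z}-\frac c{\sqrt\ell}\,\log\frac{\sqrt{\Lambda-z}+\sqrt\ell}{\sqrt{\Lambda-z}-\sqrt\ell}\quad\text{for all }z<b.
\end{equation}
In particular, $a_E\geq\Lambda-4c$.
\end{lemma}

\begin{proof}
Suppose first that $K$ is not polar. Then $c>0$, because $\capa K\leq\ell/4$. Let $\omega$ be the equilibrium measure of $K$. It is a probability measure without atoms and, by Frostman's theorem,
$$\int\log\frac1{|x-y|}\,d\omega(y)=\log\frac1{\capa K}\quad\text{for q.e. }x\in K.$$
For $z\in\CC\setminus[\Lambda,+\infty)$ and $y\in[b,\Lambda)$, we write $s=\sqrt{\Lambda-z}$, $t=\sqrt{\Lambda-y}$, and we set
$$g(z,y):=\log\left|\frac{s+t}{s-t}\right|,\qquad P(z):=\int\frac{g(z,y)}{\sqrt{\Lambda-y}}\,d\omega(y).$$
If $z<b$, then $s>\sqrt\ell\geq t$, and $t^{-1}\log\frac{s+t}{s-t}$ is increasing in $t$. Hence
\begin{equation}\label{P}
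P(z)\leq\frac1{\sqrt\ell}\log\frac{s+\sqrt\ell}{s-\sqrt\ell}\quad\text{for }z<b.
\end{equation}
Since $g$ is the Green function of $\CC\setminus[\Lambda,+\infty)$, the function $P$ is nonnegative and superharmonic there. In particular it is lower semicontinuous.

For $z=x\in[b,\Lambda)$, we have $\sinh g(x,y)=2st/|x-y|$ and $st\leq\ell$. The concavity of $\arsinh$ on $[0,+\infty)$ gives
$$g(x,y)\geq\frac{st}\ell\arsinh\frac{2\ell}{|x-y|}\geq\frac{st}\ell\log\frac{4\ell}{|x-y|}.$$
Dividing by $t$ and integrating, we find that $cP(x)\geq\sqrt{\Lambda-x}$ for q.e.\ $x\in K$.

Consider the function $p_\Lambda-M_E-cP$ in the complement of $K\cup[\Lambda,+\infty)$. It is subharmonic, and it is bounded from above because $M_E\geq p_b$. Its upper limit is nonpositive on $[\Lambda,+\infty)$ and q.e.\ on $K$. So the function is nonpositive, and \eqref{Mcap} follows from \eqref{P}. If $K$ is polar, the same argument applies without the term $cP$.

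Finally, as $z\to-\infty$, the right-hand side of \eqref{Mcap} equals
$$\sqrt{-z}+\frac{\Lambda-4c+o(1)}{2\sqrt{-z}}.\qedhere$$
\end{proof}

The second lemma rests on a comparison with a semicircle which is well known for periodic spectra, see \cite{MO,KK}.

\begin{lemma}\label{lem:gaps}
Let $E\subset[b,+\infty)$ be an Akhiezer--Levin set and let $(\alpha_j,\beta_j)\subset(b,+\infty)$ be disjoint generalised gaps of $E$. Set $A_j:=\sqrt{\alpha_j-b}$ and $B_j:=\sqrt{\beta_j-b}$. Then
\begin{equation}\label{Mgaps}
M_E(b-k^2)-k\geq\frac k4\sum_j\frac{(B_j-A_j)^2}{k^2+B_j^2}\quad\text{for all }k>0.
\end{equation}
In particular, $\sum_j(B_j-A_j)^2\leq2(a_E-b)$.
\end{lemma}

\begin{proof}
The function $M_E$ extends harmonically across each $(\alpha_j,\beta_j)$. Let $(A,B)$ be one of the intervals $(A_j,B_j)$ or $(-B_j,-A_j)$. In the domain $(\CC\setminus\R)\cup(A,B)$, the function $M_E(b+\zeta^2)$ is harmonic and at least $|\im\zeta|$. The function $\re\sqrt{(\zeta-A)(B-\zeta)}$ is harmonic in the same domain, vanishes on its boundary, and differs from $|\im\zeta|$ by a bounded function. By the extended maximum principle, it lies below $M_E(b+\zeta^2)$.

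On $(A,B)$, the measure $\nu$ in \eqref{Herglotz} has density $M_E(b+t^2)$. Therefore
$$\nu\big((A,B)\big)\geq\int_A^B\sqrt{(t-A)(B-t)}\,dt=\frac\pi8(B-A)^2.$$
We obtain \eqref{Mgaps} by taking $\zeta=ik$ in \eqref{Herglotz}. For the last statement, we multiply \eqref{Mgaps} by $4k$ and let $k\to+\infty$.
\end{proof}

\section{The Euclidean case}

To apply Proposition \ref{pro:rate}, we need a lower bound for the positive supersolutions of $(H-z)u=0$. If $V$ is bounded and $z<\inf V$, they cannot decay at a rate larger than $\sqrt{\sup V-z}$, see \cite[Theorem 1.4]{Rossi}. Lower bounds involving integrals along paths were obtained by Carmona and Simon \cite{CaS} with probabilistic methods. The version below involves only averages of $V$ along a tube, and has explicit constants. Its proof uses Moser's logarithmic test function \cite{Moser61}.

\begin{lemma}\label{lem:slide}
Let $\vp\in C_c^\infty(\R^N)$ be real, with $\|\vp\|_2=1$, and let $B$ be a ball containing its support. Let $|e|=1$ and $\vp_s:=\vp(\cdot-se)$. For $z<\inf\sigma(H)$, the function $u:=(H-z)^{-1}\one_B$ satisfies
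$$\int u\,\vp_L^2\geq\frac1{Q(\vp)-z}\exp\left(-\int_0^L\sqrt{Q(\vp_s)-z}\,ds\right)\quad\text{for all }L>0.$$
\end{lemma}

\begin{proof}
The function $u$ is real. Testing its equation against $u^-$ gives $Q(u^-)-z\|u^-\|_2^2\leq0$, whence $u\geq0$.

For $\e\in(0,1)$, set $w:=\log(u+\e)\in H^1_{loc}(\R^N)$. The function $\vp_s^2/(u+\e)$ is bounded, compactly supported and in $H^1(\R^N)$, so it is an admissible test function. Moreover,
$$\nabla u\cdot\nabla\frac{\vp_s^2}{u+\e}=|\nabla\vp_s|^2-|\vp_s\nabla w-\nabla\vp_s|^2.$$
The equation for $u$ thus yields
\begin{equation}\label{Picone}
\int|\vp_s\nabla w-\nabla\vp_s|^2+\int_B\frac{\vp_s^2}{u+\e}=q_\e(s),
\end{equation}
where
$$q_\e(s):=\int|\nabla\vp_s|^2+(V-z)\frac u{u+\e}\,\vp_s^2.$$

We follow the mean of $w$ along the segment, namely $F(s):=\int w\vp_s^2$. Since $\int\vp_s\,\partial_e\vp_s=0$, we have
$$F'(s)=\int\vp_s^2\,\partial_ew=\int\vp_s\big(\vp_s\,\partial_ew-\partial_e\vp_s\big).$$
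Hence $|F'(s)|\leq\sqrt{q_\e(s)}$, by \eqref{Picone} and the Cauchy--Schwarz inequality. At the starting point, Jensen's inequality and \eqref{Picone} give
$$e^{-F(0)}\leq\int\frac{\vp^2}{u+\e}\leq q_\e(0).$$
Consequently,
\begin{equation}\label{F}
\int\vp_s^2\log(u+\e)\geq-\log q_\e(0)-\int_0^s\sqrt{q_\e(\tau)}\,d\tau\quad\text{for }s\in[0,L].
\end{equation}

The functions $q_\e$ are bounded on $[0,L]$ uniformly in $\e$, because $V\in L^1_{loc}$. So the left-hand side of \eqref{F} stays bounded from below as $\e\to0$. As $\log(u+\e)\leq u$, this forces $u>0$ a.e.\ on $\{\vp_s\neq0\}$. It follows that $q_\e(s)\to Q(\vp_s)-z$ for each $s\in[0,L]$. Finally, $\int(u+\e)\vp_L^2\geq e^{F(L)}$ by Jensen's inequality. We conclude by using \eqref{F} with $s=L$ and letting $\e\to0$, by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Martin}]
Let $b:=\inf\sigma(H)$, so that $b\leq m$, and fix $m'>m$. By \eqref{m}, there are a function $\vp$, points $x_j$, unit vectors $e_j$ and lengths $1<\ell_j\to+\infty$ such that
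$$\int_0^{\ell_j}W_j(s)\,ds\leq m'\ell_j,\qquad\text{where }W_j(s):=Q\big(\vp(\cdot-x_j-se_j)\big).$$
Since $W_j\geq b$, there is $s_j\in[0,1]$ with $W_j(s_j)-b\leq(m'-b)\ell_j$.

Take $\rho$ such that $\supp\vp\subset B_\rho$. Let $f_j$ be the indicator function of $B_\rho(x_j+s_je_j)$ and let $g_j$ be the function $\vp^2(\cdot-x_j-\ell_je_j)$, both divided by their $L^2$ norms. These norms do not depend on $j$, and the supports are at distance $L_j=\ell_j+O(1)$. For $z<b$, the Cauchy--Schwarz inequality gives
$$\int_{s_j}^{\ell_j}\sqrt{W_j(s)-z}\,ds\leq\ell_j\sqrt{m'-z}.$$
By Lemma \ref{lem:slide}, there is thus $c>0$ independent of $j$ such that
$$\langle(H-z)^{-1}f_j,g_j\rangle\geq\frac{c\,e^{-\ell_j\sqrt{m'-z}}}{b-z+(m'-b)\ell_j}.$$

Hence Proposition \ref{pro:rate} applies with $H_j=H$ and $\gamma(z)=\sqrt{m'-z}$. The limit spectrum is $\sigma(H)$, which can be replaced by $S$ owing to \eqref{polar}. Letting $m'\searrow m$ gives the bound on $M_S$, and then letting $z\to-\infty$ gives $a_S\leq m$.
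\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
By Theorem \ref{thm:Martin} and \eqref{Herglotz}, we have $\lambda_0\leq a_S\leq m$. Let $\Lambda>m$ and apply Lemma \ref{lem:cap} with $E=S$ and $b=\lambda_0$. We get $4c\geq\Lambda-m>0$. Thus $K=S\cap[\lambda_0,\Lambda]$ is not polar, and
$$\log\frac{4(\Lambda-\lambda_0)}{\capa K}\leq\frac{4(\Lambda-\lambda_0)}{\Lambda-m}.$$
This is \eqref{cap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Statement (i) follows from Theorem \ref{thm:Martin} and Lemma \ref{lem:gaps} with $b=\lambda_0$. For (ii), suppose that $S\cap(-\infty,m)$ is polar. By \eqref{polar}, $S':=S\cap[m,+\infty)$ is an Akhiezer--Levin set with $a_{S'}=a_S\leq m$. Lemma \ref{lem:gaps} with $b=m$ shows that $S'$ meets every open interval in $(m,+\infty)$. Being closed, it equals $[m,+\infty)$.
\end{proof}

We now justify the comparison of $m$ with the volume averages of $V$.

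\begin{lemma}\label{lem:mean}
Inequality \eqref{mean} holds.
\end{lemma}

\begin{proof}
Applying \eqref{V-} to the translates of a cut-off function, we see that $V^-$ is uniformly locally integrable. So the right-hand side $\overline V$ of \eqref{mean} is not $-\infty$, and we may assume that it is finite. Let $\vp$ be as in \eqref{m}, with support in $B_\rho$, and set $W(x):=Q(\vp(\cdot-x))$. For large $R$ and any $y$,
$$\int_{B_{R-\rho}(y)}W=|B_{R-\rho}|\,\|\nabla\vp\|_2^2+\int V\chi,$$
where $\chi:=\one_{B_{R-\rho}(y)}*\vp^2$ lies between $\one_{B_{R-2\rho}(y)}$ and $\one_{B_R(y)}$. Hence
$$\int V\chi\leq\int_{B_R(y)}V+CR^{N-1},$$
with $C$ independent of $y$ and $R$. There is thus a sequence of balls, with radii $r_j\to+\infty$, on which the mean of $W$ is at most $\overline V+\|\nabla\vp\|_2^2+o(1)$.

In such a ball, the chords parallel to a given direction and longer than $\sqrt{r_j}$ fill a proportion $1-o(1)$ of the volume. Since $W\geq\inf\sigma(H)$, Fubini's theorem provides one of these chords on which the mean of $W$ is at most $\overline V+\|\nabla\vp\|_2^2+o(1)$. Therefore $m\leq\overline V+\|\nabla\vp\|_2^2$. The last term can be made arbitrarily small by dilating $\vp$.
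\end{proof}

We end the section with the examples showing optimality.

\begin{proposition}\label{pro:sharp}
For every $N\geq1$ and $k\in(0,1)$, there is a bounded potential on $\R^N$ such that
$$S=[k^2,1]\cup[1+k^2,+\infty)\qquad\text{and}\qquad a_S=m.$$
The ratio of the two sides of \eqref{cap}, with $\Lambda=1+k^2$, tends to $1$ as $k\to1$. The ratio of the two sides of \eqref{gaps}, for the gap $(1,1+k^2)$, tends to $1$ as $k\to0$.
\end{proposition}

\begin{proof}
On the line, the Lam\'e potential $V_1(x)=2k^2\sn^2(x,k)$ is periodic and has spectrum $\Sigma:=[k^2,1]\cup[1+k^2,+\infty)$, see \cite{MW}. Its mean is $\overline V_1=2(1-\mathsf E/\mathsf K)$, where $\mathsf K,\mathsf E$ are the complete elliptic integrals of modulus $k$. As for every periodic potential on the line, $a_\Sigma=\overline V_1$, see \cite{MO} and \cite[Section 1]{EL}.

If $N=1$, we take $V=V_1$, and $m\leq\overline V_1$ by \eqref{mean}. If $N\geq2$, we choose a bounded potential $V_2$ on $\R^{N-1}$ such that $-\Delta+V_2$ has the eigenvalue $0$ and the rest of its spectrum lies in $[1,+\infty)$. It can be obtained from a square well having a negative eigenvalue, by rescaling and adding a constant. We set $V(x_1,x'):=V_1(x_1)+V_2(x')$. The spectrum of $H$ is the sum of the two spectra, which is $\Sigma$. Consider in \eqref{m} the direction of the $x_1$-axis and the functions $\vp_1(x_1)\vp_2(x')$, with $\|\vp_1'\|_2$ small and $\vp_2$ close in $H^1$ to the ground state of $-\Delta+V_2$. We get $m\leq\overline V_1$ again. In both cases $S=\Sigma$, because $\Sigma$ has no isolated points, and Theorem \ref{thm:Martin} gives $a_S=m=\overline V_1$.

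Let $\Lambda=1+k^2$ and $k':=\sqrt{1-k^2}$. Then $\Lambda-\lambda_0=1$ and the left-hand side of \eqref{cap} is $k'^2/4$. As $k\to1$, we have $\mathsf K=\log(4/k')+o(1)$ and $\mathsf E=1+O(k'^2\mathsf K)$. Thus
$$\frac4{\Lambda-m}=\frac{4\mathsf K}{2\mathsf E-k'^2\mathsf K}=2\log\frac4{k'}+o(1),$$
and the right-hand side of \eqref{cap} is $(1+o(1))k'^2/4$.

As $k\to0$, we have $\mathsf E/\mathsf K=1-k^2/2-k^4/16+O(k^6)$, so $2(m-\lambda_0)\sim k^4/4$. The left-hand side of \eqref{gaps} is $(1-k')^2\sim k^4/4$.
\end{proof}

\section{The Riemannian case}

In this section $X$ is a connected, complete manifold of dimension $N\geq2$ satisfying \eqref{Ric}, and $h=(N-1)\kappa$. There are no translations with which to slide a bump, so we use a radial barrier. Let $r$ be the distance from a point of $X$. By the Laplacian comparison theorem \cite[Chapter I]{SY},
\begin{equation}\label{Lap}
-\int\nabla r\cdot\nabla\xi\leq\int\Big(h+\frac{N-1}r\Big)\xi
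\end{equation}
for every Lipschitz-continuous $\xi\geq0$ with compact support. At large distance, the geometry therefore acts at worst as a drift of size $h$. The right-hand side of \eqref{MRic} is the rate of decay for the equation $\psi''+h\psi'+z\psi=0$. For positive supersolutions of Euclidean equations with a drift bounded by $h$, this rate is obtained in \cite[Theorem 1.4]{Rossi}. We need a form of the estimate which is uniform with respect to the manifold.

\begin{lemma}\label{lem:barrier}
Let $z<0$ and $\rho>0$, and set
$$h_\rho:=h+\frac{N-1}\rho,\qquad\mu:=\frac{h_\rho}2+\sqrt{\frac{h_\rho^2}4-z}.$$
There is $A>0$, depending only on $N,h,\rho,z$, such that for all $x,y\in X$,
$$\big\langle(-\Delta-z)^{-1}\one_{B_\rho(x)},\one_{B_\rho(y)}\big\rangle\geq A^{-1}e^{-\mu\dist(x,y)}\,|B_\rho(x)|^{1/2}\,|B_\rho(y)|^{1/2}.$$
\end{lemma}

\begin{proof}
Let $r:=\dist(\cdot,x)$ and $\eta:=\psi(r)$, where
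$$\psi(r):=\begin{cases}
\displaystyle1+\frac{\mu(\rho^2-r^2)}{2\rho}&\text{if }0\leq r\leq\rho,\\[6pt]
e^{-\mu(r-\rho)}&\text{if }r>\rho.
\end{cases}$$
The function $\psi$ is decreasing and $\psi'$ is Lipschitz-continuous. Since $\mu>h$, Bishop's volume comparison theorem implies that $\eta\in H^1(X)$.

Let $\chi\geq0$ be Lipschitz-continuous with compact support. Taking $\xi=-\psi'(r)\chi$ in \eqref{Lap}, we obtain
$$\int\nabla\eta\cdot\nabla\chi-z\eta\chi\leq\int\left[-\psi''-\Big(h+\frac{N-1}r\Big)\psi'-z\psi\right]\chi.$$
For $r>\rho$, the bracket is at most $(-\mu^2+h_\rho\mu-z)\psi=0$. For $r<\rho$, it is at most
$$A:=\frac{N\mu}\rho+h\mu+|z|\Big(1+\frac{\mu\rho}2\Big).$$
Setting $u:=(-\Delta-z)^{-1}\one_{B_\rho(x)}$, we thus have
$$\int\nabla(\eta-Au)\cdot\nabla\chi-z(\eta-Au)\chi\leq0.$$
Because $X$ is complete, this extends by density to all nonnegative $\chi\in H^1(X)$. The choice $\chi=(\eta-Au)^+$ gives $Au\geq\eta$.

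In $B_\rho(y)$ we have $r\leq\dist(x,y)+\rho$, and so
$$\langle u,\one_{B_\rho(y)}\rangle\geq A^{-1}e^{-\mu\dist(x,y)}|B_\rho(y)|.$$
The left-hand side is symmetric in $x$ and $y$. Hence the same bound holds with $|B_\rho(x)|$ in place of $|B_\rho(y)|$, and we take the geometric mean of the two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ric}]
In both cases we have a sequence of manifolds $X_j$, constant in the noncompact case, and points $x_j,y_j\in X_j$ with $\dist(x_j,y_j)\to+\infty$. Fix $\rho>0$ and let $f_j,g_j$ be the indicator functions of $B_\rho(x_j)$ and $B_\rho(y_j)$, normalised in $L^2(X_j)$. Their supports are at distance $\dist(x_j,y_j)+O(1)$. By Lemma \ref{lem:barrier}, condition \eqref{lower} holds with $b=0$ and
$$\gamma(z)=\frac{h_\rho}2+\sqrt{\frac{h_\rho^2}4-z}.$$
Proposition \ref{pro:rate}, together with \eqref{polar} in the noncompact case, shows that $E$ is an Akhiezer--Levin set with $M_E\leq\gamma$ in $(-\infty,0)$. Letting $\rho\to+\infty$ we get \eqref{MRic}.

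Let $\Lambda>h^2$. We can fix $z<0$, depending only on $\Lambda$ and $h$, so close to $0$ that
$$\sqrt{\Lambda-z}>\frac h2+\sqrt{\frac{h^2}4-z}.$$
We compare \eqref{MRic} with \eqref{Mcap}, where $b=0$ and $\ell=\Lambda$. This gives $c\geq c_0$ for some $c_0>0$ depending only on $\Lambda$ and $h$. That is,
$$\capa\big(E\cap[0,\Lambda]\big)\geq4\Lambda e^{-\Lambda/c_0}.$$

Finally, let $\Lambda>0$ be arbitrary and $k:=\sqrt\Lambda$. By \eqref{MRic}, $M_E(-k^2)-k\leq h$. For generalised gaps contained in $(0,\Lambda)$ we have $B_j\leq k$ in \eqref{Mgaps}, and therefore
$$h\geq\frac1{8k}\sum_j\big(\sqrt{\beta_j}-\sqrt{\alpha_j}\big)^2.$$
This is \eqref{gapsRic}.
\end{proof}

\end{document}
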